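\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Convexity for the American put and the Stefan problem]{Convexity for the American put with dividends and for the one-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free boundary in the parabolic obstacle problem
\[
\min\Big\{\partial_\tau P-\tfrac{\sigma^2}{2}S^2P_{SS}-(r-q)SP_S+rP,\ P-(1-S)_+\Big\}=0,
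\]
which is the exercise boundary of the American put. We prove that it is convex whenever $0\le q\le r$. In fact, its logarithm is a convex function of $\sqrt\tau$. If $q>r$, convexity fails for all large $\sigma$. The same method shows that, in the one-phase Stefan problem in $\R^n$, a convex body of water with uniform initial temperature stays convex for all time. No finite power concavity of the initial temperature can replace uniformity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Fix an interest rate $r>0$, a dividend rate $q\ge0$ and a volatility $\sigma>0$. In the Black--Scholes model, the price $P(S,\tau)$ of the American put with strike $1$ and time to maturity $\tau$ is the bounded solution of
\begin{equation}\label{eq:put}
\begin{cases}
\min\big\{\partial_\tau P-\frac{\sigma^2}{2}S^2P_{SS}-(r-q)SP_S+rP,\ P-(1-S)_+\big\}=0,& S,\tau>0,\\
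P(S,0)=(1-S)_+.
\end{cases}
\end{equation}
The contact set has the form $\{S\le S_*(\tau)\}$, and $S_*$ is called the exercise boundary. Our main question is whether $S_*$ is convex.

For $q=0$, convexity was proved by Ekstr\"om \cite{Eks} and by Chen--Chadam--Jiang--Zheng \cite{CCJZ}. Earlier results on one-dimensional Stefan problems are due to Friedman--Jensen \cite{FJ}. Liu \cite{Liu} treated the case $q+\sigma^2/2\le r$. On the other hand, Chen--Cheng--Chadam \cite{CCC} showed that $S_*$ is not convex when $q$ is slightly larger than $r$. Convexity has been expected in the whole range $0\le q\le r$; see \cite{CCC,Liu}. To our knowledge, the case $\max\{0,r-\sigma^2/2\}<q\le r$ has remained open.

The derivative $\partial_\tau P$ solves a one-phase Stefan problem with variable latent heat \cite{vM}. This leads to a second question, on the classical problem
\begin{equation}\label{eq:stefan}
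\begin{cases}
\partial_tu=\Delta u&\text{in }\Omega_t=\{u(\cdot,t)>0\},\\
V=|\nabla u|&\text{on }\partial\Omega_t,\\
u=u_0\chi_K&\text{on }\{t=0\},
\end{cases}
\end{equation}
where $K\subset\R^n$ is bounded, open and convex, $u_0>0$ is bounded, and $V$ is the outer normal velocity. For which $u_0$ does the water region $\Omega_t$ stay convex? Log-concave data were proposed by Daskalopoulos--Lee \cite{DL}. However, Chau--Weinkove \cite{CW} constructed $\alpha$-concave counterexamples for every $0\le\alpha<1/2$, leaving the larger exponents undecided. Here $u_0$ is $\alpha$-concave if $u_0^\alpha$ is concave, and the cases $\alpha=0$ and $\alpha=\infty$ mean that $u_0$ is log-concave and constant, respectively.

We answer both questions by following the strategy that Jeon--Shahgholian \cite{JS} used for a singular parabolic free boundary problem outside a convex set. One takes the convex envelope of the solution in space and time together, proves that it is a subsolution, and compares it with the solution. Envelope methods go back to \cite{ALL}; see \cite{IS,ILS} for parabolic equations, \cite{HS,Pet} for Bernoulli-type free boundaries, and the survey \cite{Zha}. The notion of convexity suited to our problems is due to Borell \cite{Bor96}.

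\begin{definition}
A set $D\subset\R^n\times(0,\infty)$ is \emph{parabolically convex} if
\[
\widehat D:=\{(x,s)\,:\,s>0,\ (x,s^2)\in D\}
\]
is convex.
\end{definition}

\begin{remark}
In the terminology of \cite{JS}, this is $\frac12$-parabolic convexity. The time sections of such a set are convex. If they increase with time, then $D$ itself is convex, since $\sqrt t$ is concave.
\end{remark}

\subsection{Main results}
Our principal result is the following.

\begin{theorem}\label{thm:put}
Let $r>0$ and $q\ge0$.
\begin{enumerate}
\item[(i)] If $q\le r$, then for every $\sigma>0$ the function $s\mapsto\log S_*(s^2)$ is convex on $[0,\infty)$. In particular, $S_*''(\tau)>0$ for all $\tau>0$.
\item[(ii)] If $q>r$, then $S_*$ is not convex when $\sigma$ is sufficiently large.
\end{enumerate}
\end{theorem}

Thus the exercise boundary is convex for every volatility if and only if $q\le r$. Convexity in $\sqrt\tau$ is stronger than convexity in $\tau$, so (i) sharpens the results quoted above even for $q=0$. Part (ii) complements \cite{CCC}, where $\sigma$ is fixed and $q-r$ is small.

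Solutions of \eqref{eq:stefan} are understood in the usual weak sense, recalled in Section~\ref{sec:stefan}.

\begin{theorem}\label{thm:stefan}
\begin{enumerate}
\item[(i)] Let $n\ge1$ and $u_0\equiv M>0$, and write $\Omega_t(K)$ for the water region in \eqref{eq:stefan}. Then $\{u>0\}$ is parabolically convex, and $s\log u(x,s^2)$ is a concave function of $(x,s)$ where it is finite. In particular, $\Omega_t(K)$ is convex and $u(\cdot,t)$ is log-concave for every $t>0$. Moreover, for bounded open convex sets $K_0,K_1$,
\begin{equation}\label{eq:BM}
\Omega_{t_0}(K_0)+\Omega_{t_1}(K_1)\subset\Omega_t(K_0+K_1)\quad\text{if }\sqrt t=\sqrt{t_0}+\sqrt{t_1}.
\end{equation}
\item[(ii)] Let $n\ge2$, and let $f$ be positive, continuous and nonconstant on an open convex set $U$. Then there is a convex polytope $K\Subset U$ such that, for $u_0=f$, the set $\Omega_t$ is not convex for some $t>0$. For every $\alpha\in(0,\infty)$, the same happens for some smooth convex $K$ and $u_0=\psi^{1/\alpha}$, where $\psi\in C^\infty(\overline K)$ is concave and vanishes on $\partial K$.
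\end{enumerate}
\end{theorem}

Hence, for $n\ge2$, $\alpha$-concavity of $u_0$ guarantees convexity for all time exactly when $\alpha=\infty$. Unlike \cite{CW}, we do not claim that the loss of convexity in (ii) is instantaneous.

Let us explain why the envelope must be taken in space and time. Log-concavity bounds the heat flux on a flat piece of the convex hull from below by a \emph{geometric} mean of the fluxes at the contact points. If the hull is taken at a fixed time, the flat piece moves with the \emph{arithmetic} mean of their velocities, and this bound is too weak. In the variables $(x,\sqrt t)$, the contact points share a supporting hyperplane. Hence $\sqrt t\,V$ has the same value at all of them, and the two means coincide. For the put, the drift, the discount and the variable latent heat contribute an explicit factor, which has the required convexity when $q\le r$. The final comparison uses a heat balance for the put. For \eqref{eq:stefan}, it uses a variant of the Lavrentiev principle employed in \cite{JS}.

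The following questions are not settled here.
\begin{enumerate}
\item For given $q>r$, which volatilities give a convex exercise boundary?
\item Does Theorem~\ref{thm:put} have a counterpart for jump diffusions?
\item Does a convex piece of ice in water of uniform initial temperature stay convex?
\end{enumerate}

\subsection{Notation}
We write $s=\sqrt t$ and $z=(x,s)$, and call $s$ the height of $z$. Sums of sets are Minkowski sums. We denote by $W$ the Brownian motion with generator $\Delta$ and $W_0=0$. To $z=(x,s)$ we attach two random curves, parametrized by $\theta\in[0,1]$:
\[
X^z_\theta:=\big(x+sW_{1-\theta^2},\,\theta s\big),\qquad
\mathring X^z_\theta:=\big(\theta^2x+s(W_{\theta^2}-\theta^2W_1),\,\theta s\big).
\]
By Brownian scaling, they represent a Brownian path run backward in time from $(x,s^2)$ and a Brownian bridge from $(0,0)$ to $(x,s^2)$. For an open set $G\subset\R^n\times(0,\infty)$, put
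\[
\varrho_G(z):=\PP\big(X^z_\theta\in G\text{ for all }0<\theta<1\big),
\]
and define $\mathring\varrho_G$ in the same way with $\mathring X^z$.

\section{Reformulated problems}

In this section we express both free boundary conditions through these survival probabilities.

\subsection{The put}
Set $x=-\log S$, $t=\sigma^2\tau/2$, $p(x,t)=P(S,\tau)$ and $b(t)=-\log S_*(\tau)$. Let
\[
k:=\frac{2r}{\sigma^2},\quad \ell:=\frac{2q}{\sigma^2},\quad a:=k-\ell-1,\quad L:=\partial_{xx}-a\partial_x-k,\quad \la(x):=k-\ell e^{-x}.
\]
The payoff $g(x):=(1-e^{-x})_+$ satisfies $Lg=\delta_0-\la\chi_{(0,\infty)}$. The fundamental solution of $\partial_t-L$ is
\[
\Gamma_t(x)=\Gamma(x,t):=\frac1{\sqrt{4\pi t}}\exp\Big(-\frac{(x-at)^2}{4t}-kt\Big).
\]
We use the following known facts. See \cite{Det} for (P1) and (P2), and \cite{BX,CC} for strict monotonicity and (P3).
\begin{enumerate}
\item[(P1)] The function $b$ is continuous and strictly increasing on $[0,\infty)$, with $b(0)=\log\max\{1,q/r\}$. It is bounded by the perpetual boundary $b_\infty=\log(1+1/\beta)$, where $\beta$ is the positive root of $\beta(\beta-a)=k$.
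\item[(P2)] The function $p$ is nondecreasing in $t$, and is $C^1$ in $x$ for $t>0$. We have $p=g$ for $x\ge b(t)$, while $p>g$ and $p_t=Lp$ for $x<b(t)$. The early exercise premium formula holds:
\[
p(\cdot,t)=\Gamma_t*g+\int_0^t\Gamma_{t'}*\big(\la\chi_{(b(t-t'),\infty)}\big)\,dt'.
\]
\item[(P3)] $b\in C^\infty(0,\infty)$.
\end{enumerate}
Since $\Gamma_t*g-g=\int_0^t\Gamma_{t'}*Lg\,dt'$, the premium formula can be written as
\begin{equation}\label{eq:duhamel}
p(\cdot,t)-g=\int_0^t\Gamma_{t'}\,dt'-\int_0^t\Gamma_{t'}*\big(\la\chi_{(0,b(t-t'))}\big)\,dt'.
\end{equation}

Outside the appendix we assume $q\le r$. Then $b(0)=0$ and $\la>0$ on $(0,\infty)$. Put
\[
v:=p_t,\qquad B(s):=b(s^2),\qquad H:=\{(x,s)\,:\,s>0,\ x<B(s)\}.
\]
By (P3) and boundary Schauder estimates, $p$ is smooth up to the curve $x=b(t)$ from the left for $t>0$. On this curve $p-g=(p-g)_x=0$. Hence $v=0$ there, and the equation gives $(p-g)_{xx}=\la$. Differentiating $(p-g)_x=0$ along the curve, we obtain the Stefan condition
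\begin{equation}\label{eq:put-stefan}
|v_x(b(t),t)|=\la(b(t))\,b'(t).
\end{equation}

The initial datum of $v$ is a point mass located on the free boundary, so the next representation needs a proof.

\begin{lemma}\label{lem:rep}
There is a constant $c>0$ such that $v(x,s^2)=c\,\Gamma(x,s^2)\,\mathring\varrho_H(x,s)$ in $H$.
\end{lemma}

\begin{proof}
The last integral in \eqref{eq:duhamel} is nondecreasing in $t$, so $0\le v\le\Gamma$. The quotient $\phi:=v/\Gamma$ takes values in $[0,1]$, vanishes for $x\ge b(t)$, and satisfies
\[
\phi_t=\phi_{xx}-\frac xt\,\phi_x\quad\text{for }x<b(t).
\]
Fix $x<b(t)$, and let $(Z_{t'})_{0\le t'\le t}$ be the Brownian bridge from $0$ to $x$. Run backward in time, it has generator $\partial_{xx}-(x/t')\partial_x$. Thus, as $t'$ decreases, $\phi(Z_{t'},t')$ stopped on the curve is a bounded martingale. By martingale convergence,
\[
\phi(x,t)=\EE\big[\Phi\,;\,Z_{t'}<b(t')\text{ for all }0<t'<t\big],\qquad \Phi:=\limsup_{j\to\infty}\phi(Z_{1/j},1/j).
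\]
The path functional $\Phi$ depends only on the germ at time $0$. By Blumenthal's zero--one law, it equals a constant $c$ almost surely under Wiener measure. On $[0,t/2]$ the law of $Z$ is equivalent to Wiener measure, so $\Phi=c$ almost surely for every $(x,t)$. Finally, $c>0$ because $v\not\equiv0$.
\end{proof}

The comparison step rests on the following heat balance: a boundary that lies farther from the source absorbs less heat.

\begin{lemma}\label{lem:balance}
Let $b^*\in C([0,\infty))\cap C^{1,1}_{\rm loc}(0,\infty)$ satisfy $b^*\ge b$. Put
\[
H^*:=\{(x,s)\,:\,s>0,\ x<b^*(s^2)\},\qquad v^*(x,s^2):=c\,\Gamma(x,s^2)\,\mathring\varrho_{H^*}(x,s)\ \text{ in }H^*.
\]
Then $v^*$ is $C^1$ in $x$ up to the curve $x=b^*(t)$, vanishes there, and
\[
\int_0^t|v^*_x(b^*(t'),t')|\,dt'\le\int_0^{b(t)}\la(x)\,dx\quad\text{for all }t>0.
\]
\end{lemma}

\begin{proof}
Let $Y_t:=at+W_t$ and
\[
\zeta:=\inf\{t>0: Y_t\ge b(t)\},\qquad \zeta^*:=\inf\{t>0: Y_t\ge b^*(t)\}.
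\]
The density of $Y_t$ is $e^{kt}\Gamma_t$, and $Y$ conditioned on its endpoint is a Brownian bridge. Hence $\pi(\cdot,t):=c^{-1}e^{kt}v^*(\cdot,t)$ is the density of $Y_t$ on the event $\{\zeta^*>t\}$. By the Markov property, for $t>\delta>0$ the function $\pi$ solves $\pi_t=\pi_{xx}-a\pi_x$ in $\{x<b^*(t)\}$, with zero lateral values and bounded initial datum $\pi(\cdot,\delta)$. After flattening the curve, Schauder estimates show that it is a classical solution up to the curve. It has Gaussian decay as $x\to-\infty$, so
\[
\frac d{dt}\PP(\zeta^*>t)=\frac d{dt}\int_{-\infty}^{b^*(t)}\pi\,dx=-|\pi_x(b^*(t),t)|.
\]
Therefore
\begin{equation}\label{eq:flux}
\int_0^t|v^*_x(b^*(t'),t')|\,dt'=c\,\EE\big[e^{-k\zeta^*};\,0<\zeta^*\le t\big].
\end{equation}
By Lemma~\ref{lem:rep}, all of this also applies to $b$, $v$ and $\zeta$. In particular, $\PP(\zeta>0)>0$ because $v\not\equiv0$, and the zero--one law gives
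\begin{equation}\label{eq:zeta}
\zeta>0\quad\text{almost surely}.
\end{equation}
Since $\zeta^*\ge\zeta>0$, the right-hand side of \eqref{eq:flux} is at most
\[
c\,\EE\big[e^{-k\zeta};\,0<\zeta\le t\big]=\int_0^t|v_x(b(t'),t')|\,dt'.
\]
By \eqref{eq:put-stefan}, this equals $\int_0^{b(t)}\la$.
\end{proof}

\subsection{The regularized Stefan problem}\label{sec:stefan}
Let $E:=(1+u_0)\chi_K$ be the initial enthalpy. The weak solution of \eqref{eq:stefan} is $u=w_t$, where
\begin{equation}\label{eq:obstacle}
\min\{w_t-\Delta w+1-E,\ w\}=0\ \text{ in }\R^n\times(0,\infty),\qquad w(\cdot,0)=0.
\end{equation}
We recall some standard facts \cite{FK,Fri}. For every bounded $E\ge0$, problem \eqref{eq:obstacle} has a unique solution that is bounded for bounded times and locally in $W^{2,1}_m$ for all $m<\infty$. The comparison principle holds, and solutions with data $E$ and $\tilde E$ satisfy
\begin{equation}\label{eq:stab}
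(w-\tilde w)_+(\cdot,t)\le\int_0^te^{t'\Delta}(E-\tilde E)_+\,dt'.
\end{equation}
In particular, bounded almost everywhere convergence of the data implies locally uniform convergence of the solutions.

For $E=(1+u_0)\chi_K$ we have $0\le u\le\sup u_0$, and $D:=\{w>0\}$ contains $K\times(0,\infty)$. In $D$ the function $u$ is caloric, and it is positive by the strong maximum principle. The sets $\Omega_t$ are the time sections of $D$. Since $\Delta w\ge1$ in $\Omega_t\setminus\overline K$, we have the nondegeneracy estimate
\begin{equation}\label{eq:nondeg}
\sup_{|y-x|<R}w(y,t)\ge\frac{R^2}{2n}\quad\text{if }(x,t)\in\overline D\text{ and }0<R\le\dist(x,K).
\end{equation}
We also use the theorem of Caffarelli \cite{Caf} and Kinderlehrer--Nirenberg \cite{KN}; see also \cite[Chapter~2]{Fri}.
\begin{enumerate}
\item[(R)] Let $(x_0,t_0)\in\partial D$ with $t_0>0$ and $x_0\notin\overline K$. If $\{w(\cdot,t_0)=0\}$ has positive density at $x_0$, then near $(x_0,t_0)$, after a spatial rotation, $D=\{x_n<\varphi(x_1,\dots,x_{n-1},t)\}$ with $\varphi\in C^\infty$, and $w$ is $C^\infty$ up to this graph.
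\end{enumerate}

When $u_0\equiv M$, we write $G(K,M):=\widehat D$. This set is nondecreasing in $K$ and $M$, and $G(\rho K,M)=\rho\,G(K,M)$ for $\rho>0$. From \eqref{eq:nondeg} and $w\le Mt$ we get
\begin{equation}\label{eq:speed}
\dist(x,K)\le\sqrt{2nM}\,s\quad\text{on }\overline{G(K,M)}.
\end{equation}
We call a bounded open convex set \emph{regular} if it satisfies the interior ball condition.

\begin{lemma}\label{lem:reg}
Let $K$ be regular and $G=G(K,M)$. Then $u(x,s^2)=M\varrho_G(x,s)$ in $G$. Near each $(x,s)\in\partial G$ with $s>0$, the set $G$ is a smooth domain. Its outer normal there has the form $(\nu,-\gamma)$ with $|\nu|=1$ and $\gamma>0$, and
\begin{equation}\label{eq:slope}
\lim_{\e\to0+}\frac{\varrho_G(x-\e s\nu,s)}{\e}=\frac{\gamma}{2M}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1 (Regularity).} The function $w$ is positive and supercaloric in $K\times(0,\infty)$, and $\nabla w=0$ wherever $w=0$. By Hopf's lemma, $w>0$ on $\overline K\times(0,\infty)$.

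We now use the classical reflection argument; cf.\ \cite{Mat}. Suppose $K\subset\{x\cdot e<d\}$ for a unit vector $e$. In $\{x\cdot e>d\}$, the comparison principle shows that $w$ lies below its reflection in $\{x\cdot e=d\}$. Thus $\partial_ew\le0$ on this hyperplane. If $x_0\notin\overline K$, the directions $e$ with $x_0\cdot e>\sup_{y\in K}y\cdot e$ form a nonempty open set. So if $w(x_0,t_0)=0$, then $w(\cdot,t_0)$ vanishes on an open cone with vertex $x_0$. Hence (R) applies at every point of $\partial D$ with $t_0>0$.

Let $\nu$ be the outer unit normal of $\Omega_t$. Differentiating $w=\nabla w=0$ along the free boundary and using the equation, we get $u=0$, $D^2w=\nu\otimes\nu$ and $\nabla u=-V\nu$ there. By Hopf's lemma, $V>0$. In the variables $(x,s)$ the outer normal is $(\nu,-\gamma)$, where $\gamma=2sV$, and
\begin{equation}\label{eq:expand}
u(x-\e s\nu,s^2)=\e\gamma/2+o(\e).
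\end{equation}

\medskip\noindent\emph{Step 2 (Representation).} The function $w-Mt$ is caloric in $K\times(0,\infty)$ with zero initial values, so $u\to M$ at every point of $K\times\{0\}$. For $(x,t)\in D$, the process $u(x+W_{t'},t-t')$, stopped on leaving $D$, is a bounded martingale. If the path leaves $D$ at some $t'<t$, the final value is $0$. Otherwise $x+W_t\in\overline K$ by \eqref{eq:speed}. Since $\partial K$ is a null set, the final value is then almost surely $M$. This proves $u=M\varrho_G$, and \eqref{eq:slope} follows from \eqref{eq:expand}.
\end{proof}

Theorem~\ref{thm:stefan}(i) will be deduced from the following regularized statement, proved in Section~\ref{sec:convex}.

\begin{proposition}\label{prop:reg}
Let $K_0,K_1,K$ be regular, with $\overline{K_0}+\overline{K_1}\subset K$, and let $0<M<M'$. Then $G(K_0,M)+G(K_1,M)\subset G(K,M')$.
\end{proposition}

\section{Subsolution property of envelopes}

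The aim of this section is to show that the parabolic convex hull of the continuation region is a subsolution of \eqref{eq:put-stefan}. We begin with an inequality that serves both problems. Its proof follows ideas of Brascamp--Lieb \cite{BL} and Borell \cite{Bor96,Bor00}. It uses the log-concavity of Wiener measure \cite{Bor74}: if $A,A_0,A_1$ are Borel sets of paths, $0<\rho<1$, and $(1-\rho)A_0+\rho A_1\subset A$, then $\PP(A)\ge\PP(A_0)^{1-\rho}\PP(A_1)^\rho$.

\begin{lemma}\label{lem:gauss}
Let $G,G_0,G_1\subset\R^n\times(0,\infty)$ be open, and let $z_0,z_1$ have heights $s_0,s_1>0$. Suppose that $G$ contains all points of $G_0+G_1$ of height less than $s_0+s_1$. Then
\[
\varrho_G(z_0+z_1)^{s_0+s_1}\ge\varrho_{G_0}(z_0)^{s_0}\,\varrho_{G_1}(z_1)^{s_1}.
\]
The same holds for $\mathring\varrho$.
\end{lemma}

\begin{proof}
Let $A,A_0,A_1\subset C([0,1];\R^n)$ be the events defining the three probabilities. They are countable intersections of open sets. Given $\omega_i\in A_i$, put $\omega:=(s_0\omega_0+s_1\omega_1)/(s_0+s_1)$. Then
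\[
X^{z_0+z_1}_\theta(\omega)=X^{z_0}_\theta(\omega_0)+X^{z_1}_\theta(\omega_1).
\]
For $0<\theta<1$, this point lies in $G_0+G_1$ and has height less than $s_0+s_1$. Hence $\omega\in A$, and log-concavity gives the claim. The displayed identity also holds for $\mathring X$.
\end{proof}

\begin{corollary}\label{cor:concave}
If $G\subset\R^n\times(0,\infty)$ is open and convex, then $s\log\varrho_G(x,s)$ and $s\log\mathring\varrho_G(x,s)$ are concave in $G$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:gauss} with $G_0=(1-\rho)G$ and $G_1=\rho G$, and use $\varrho_{\rho G}(\rho z)=\varrho_G(z)$. The function $\mathring\varrho$ has the same scaling.
\end{proof}

By Lemma~\ref{lem:rep}, the Stefan condition \eqref{eq:put-stefan} involves the factor
\[
F(x,s):=\frac{\la(x)}{\Gamma(x,s^2)},\qquad x,s>0.
\]
We need the following property of $F$ along the lines that can support $H$.

\begin{lemma}\label{lem:factor}
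Let $q\le r$, $x_0\ge0$ and $\gamma>0$. Then $\Psi(s):=s\log F(x_0+\gamma s,s)$ is convex on $\{s>0\,:\,x_0+\gamma s\le b_\infty\}$.
\end{lemma}

\begin{proof}
Write $x=x_0+\gamma s$. Then
\[
\Psi(s)=s\log\big(\sqrt{4\pi}\,s\big)+s\log\la(x)+\frac{x^2}{4s}-\frac{axs}2+\Big(k+\frac{a^2}4\Big)s^3.
\]
The function $m:=\la'/\la=\ell/(ke^x-\ell)$ satisfies $m'=-m-m^2$. With $y:=\gamma s$ and $\eta:=y\,m(x)$, we find
\begin{equation}\label{eq:second}
s\Psi''(s)=1-ay+(2-y)\eta-\eta^2+\frac{x_0^2}{2s^2}+6\Big(k+\frac{a^2}4\Big)s^2.
\end{equation}
Note that $0<y\le x\le b_\infty$, and put $\kappa:=y/(e^y-1)\in(0,1)$. Since $\ell\le k$, we have
\[
0\le\eta\le\frac y{e^x-1}\le\kappa.
\]
By (P1), $a<\beta=1/(e^{b_\infty}-1)\le1/(e^y-1)$, so $ay\le\kappa$ as well. Thus \eqref{eq:second} gives
\[
s\Psi''(s)\ge Q(\eta):=1-\kappa+(2-y)\eta-\eta^2.
\]
The polynomial $Q$ is concave, $Q(0)=1-\kappa>0$, and
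\[
Q(\kappa)=1+\kappa-\kappa(y+\kappa)=1+\kappa-\Big(\frac{y/2}{\sinh(y/2)}\Big)^2>0.
\]
Hence $Q>0$ on $[0,\kappa]$.
\end{proof}

Let $B^*$ be the least concave majorant of $B$ on $[0,\infty)$. Since $0\le B\le B^*\le b_\infty$, the function $B^*$ is nondecreasing. For each $\e>0$ we have $B(s)\le\e+C_\e s$, so $B^*$ is continuous with $B^*(0)=0$. It is affine on each component of $\{B^*>B\}$. At a contact point $s>0$, it lies between the smooth function $B$ and a supporting line, so it is differentiable there and $(B^*)'(s)=B'(s)$. It follows that $(B^*)'$ is locally Lipschitz in $(0,\infty)$.

Thus Lemma~\ref{lem:balance} applies to $b^*(t):=B^*(\sqrt t)$. Let $H^*$ and $v^*$ be as in that lemma. Then $H^*$ is convex and contains $H$.

\begin{proposition}\label{prop:sub}
For every $t>0$,
\[
|v^*_x(b^*(t),t)|\ge\la(b^*(t))\,(b^*)'(t).
\]
\end{proposition}

\begin{proof}
Define
\[
J(s):=2c\lim_{\e\to0+}\frac{\mathring\varrho_{H^*}(B^*(s)-\e s,s)}{\e}=\frac{2s\,|v_x^*(B^*(s),s^2)|}{\Gamma(B^*(s),s^2)}.
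\]
Since $(B^*)'(s)=2s\,(b^*)'(s^2)$, the assertion is equivalent to
\begin{equation}\label{eq:goal}
J(s)\ge(B^*)'(s)\,F(B^*(s),s)\quad\text{for all }s>0.
\end{equation}

\medskip\noindent\emph{Step 1 (Contact points).} By Lemma~\ref{lem:rep}, $v^*\ge v$. At a contact point both functions vanish and the two boundaries have the same slope. So \eqref{eq:goal} follows there from \eqref{eq:put-stefan}.

\medskip\noindent\emph{Step 2 (Endpoints of flat pieces).} Let $(s_0,s_1)$ be a component of $\{B^*>B\}$, and write $B^*(s)=x_0+\gamma s$ on it. We have $B^*(s_0)=B(s_0)$, and $x_0\ge B^*(0)=0$ by concavity. If $\gamma=0$, then $B^*=B(s_0)\le B$ on the component, which is impossible. Thus $\gamma>0$, and $s_1<\infty$ because $B^*$ is bounded.

If $s_0=0$, then $b(t)\le\gamma\sqrt t$ for small $t$. As $\limsup_{t\to0}W_t/\sqrt t=\infty$ almost surely, this contradicts \eqref{eq:zeta}. Hence $s_0$ and $s_1$ are contact points in $(0,\infty)$, and $(B^*)'=\gamma$ at both.

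\medskip\noindent\emph{Step 3 (Interior of flat pieces).} For $\e>0$, the points $(x_0+\gamma s-\e s,s)$ with $s_0\le s\le s_1$ form a segment in $H^*$. By Corollary~\ref{cor:concave}, the function
\[
s\longmapsto s\log\Big(\frac{2c}{\gamma\e}\,\mathring\varrho_{H^*}(B^*(s)-\e s,s)\Big)
\]
is concave on $[s_0,s_1]$. Letting $\e\to0$, we see that $s\log(J(s)/\gamma)$ is concave there. By Step 1, it is at least $\Psi(s)=s\log F(B^*(s),s)$ at both endpoints. Since $\Psi$ is convex by Lemma~\ref{lem:factor}, the inequality holds on all of $[s_0,s_1]$. This is \eqref{eq:goal}.
\end{proof}

\section{Convexity of the free boundaries}\label{sec:convex}

We first prove the regularized inclusion, and then the positive parts of the two theorems.

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
Write $G_i:=G(K_i,M)$ and $G:=G(K,M')$. The set $G^+:=G\cup(K\times\{0\})$ is relatively open in $\R^n\times[0,\infty)$. Suppose that the proposition fails. Then there are points $z_i=(x_i,s_i)\in\overline{G_i}$ such that
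\[
z=(x,s):=z_0+z_1\notin G^+.
\]
By \eqref{eq:speed} and compactness, we may choose them with $s$ minimal. Moreover $s>0$, by \eqref{eq:speed} and $\overline{K_0}+\overline{K_1}\subset K$. Minimality gives
\begin{equation}\label{eq:first}
\big(\overline{G_0}+\overline{G_1}\big)\cap\big(\R^n\times(0,s)\big)\subset G.
\end{equation}

Let $i$ be an index with $s_i>0$. By Lemma~\ref{lem:reg}, $z_i$ is a limit of points of $G_i$ of smaller height, so $z\in\partial G$. Let $(\nu,-\gamma)$ be the outer normal at $z$. If $z_i$ belonged to $G_i$, then \eqref{eq:first} would put a lower half-ball centered at $z$ inside $G$, which is impossible since $\nu\ne0$. So $z_i\in\partial G_i$. Let $(\nu_i,-\gamma_i)$ be the outer normal there.

Suppose that $(\xi,h)\in\R^n\times\R$ satisfies $\nu_i\cdot\xi<\gamma_ih$ and $h<0$. For small $\e>0$ we have $z_i+\e(\xi,h)\in G_i$, and hence $z+\e(\xi,h)\in G$. Thus $\nu\cdot\xi\le\gamma h$. By continuity, this conclusion holds whenever $\nu_i\cdot\xi\le\gamma_ih$ and $h\le0$. Taking first $h=0$, and then $(\xi,h)=(-\gamma_i\nu_i,-1)$, we obtain
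\begin{equation}\label{eq:normals}
\nu_i=\nu\quad\text{and}\quad\gamma_i\ge\gamma>0\qquad\text{whenever }s_i>0.
\end{equation}
Put $z_i^\e:=(x_i-\e s_i\nu,s_i)$, so that $z_0^\e+z_1^\e=(x-\e s\nu,s)$. There are two cases.

\medskip\noindent\emph{Case} $\mathbf A$. Suppose $s_0,s_1>0$. By \eqref{eq:first}, Lemma~\ref{lem:gauss} applies to $z_0^\e$ and $z_1^\e$. Dividing by $\e^s$ and using \eqref{eq:slope} and \eqref{eq:normals}, we get
\[
\Big(\frac\gamma{2M'}\Big)^s\ge\Big(\frac{\gamma_0}{2M}\Big)^{s_0}\Big(\frac{\gamma_1}{2M}\Big)^{s_1}\ge\Big(\frac\gamma{2M}\Big)^s.
\]
This contradicts $M'>M$.

\medskip\noindent\emph{Case} $\mathbf B$. Suppose that one height vanishes, say $s_0=0$. Then $X^{z_0+z_1^\e}=z_0+X^{z_1^\e}$, so \eqref{eq:first} gives $\varrho_G(z_0+z_1^\e)\ge\varrho_{G_1}(z_1^\e)$. By \eqref{eq:slope} and \eqref{eq:normals}, $\gamma/M'\ge\gamma_1/M\ge\gamma/M$. This is again a contradiction.
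\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:put}(i)]
Combining Proposition~\ref{prop:sub} with Lemma~\ref{lem:balance}, and using $b^*(0)=0$, we have
\[
\int_0^{b^*(t)}\la(x)\,dx\le\int_0^t|v_x^*(b^*(t'),t')|\,dt'\le\int_0^{b(t)}\la(x)\,dx.
\]
Since $\la>0$ on $(0,\infty)$, it follows that $b^*\le b$. Hence $B=B^*$ is concave, which is the first assertion. A concave and strictly increasing function on $[0,\infty)$ has positive derivative. Therefore
\[
b''(s^2)=\frac{sB''(s)-B'(s)}{4s^3}<0,\qquad (e^{-b})''=e^{-b}\big((b')^2-b''\big)>0.
\]
As $S_*(\tau)=e^{-b(\sigma^2\tau/2)}$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stefan}(i)]
For a bounded open convex set $K$ and large $j$, let
\[
K^j:=\{x\,:\,\dist(x,\R^n\setminus K)>2/j\}+\{x\,:\,|x|<1/j\}.
\]
These sets are regular and compactly contained in $K$, and they eventually contain any compact subset of $K$. Given $j$, choose $j'$ with $\overline{K_0^j}+\overline{K_1^j}\subset(K_0+K_1)^{j'}$. By Proposition~\ref{prop:reg} and monotonicity,
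\[
G(K_0^j,M-1/j)+G(K_1^j,M-1/j)\subset G(K_0+K_1,M).
\]
By \eqref{eq:stab}, every point of $G(K_i,M)$ belongs to $G(K_i^j,M-1/j)$ for large $j$. This proves \eqref{eq:BM}. Taking $K_0=(1-\rho)K$ and $K_1=\rho K$ and using scaling, we see that $G(K,M)$ is convex.

If $K$ is regular, then $s\log u(x,s^2)$ is concave by Lemma~\ref{lem:reg} and Corollary~\ref{cor:concave}. For general $K$, let $u_j$ be the solution with data $K^j$ and $M$. By \eqref{eq:stab}, $u_j\to u$ in the sense of distributions. Near any compact subset of $D$, the functions $u_j$ are uniformly bounded and caloric for large $j$. Hence the convergence is locally uniform in $D$, and concavity passes to the limit.
\end{proof}

\appendix

\section{Loss of convexity}

Here we show that the hypotheses $q\le r$ and $u_0\equiv M$ cannot be relaxed.

\begin{proof}[Proof of Theorem~\ref{thm:put}(ii)]
Let $d:=\log(q/r)=b(0)>0$, so that $\ell=ke^d$ and $\la(x)=k(1-e^{d-x})$. We have $a<0$, and $k\to0$, $a\to-1$ as $\sigma\to\infty$. Put
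\[
t_1:=\frac{d^2}{8\log(1/k)},\qquad t_2:=80\,t_1.
\]
Both times tend to $0$.

\medskip\noindent\emph{Step 1.} We claim that $b(t_1)\to d$. For small $k$ and $t\le t_1$, we have $\Gamma(d,t)\le e^{-d^2/(8t)}\le k$. Also $-\la\le\ell$ on $(0,\infty)$. By \eqref{eq:duhamel}, the function $h:=p(\cdot,t_1)-g$ satisfies $h(d)\le(k+\ell)t_1$.

On $(d,b(t_1))$ we have $h''-ah'=p_t+kh+\la\ge\la$, while $h=h'=0$ at $b(t_1)$. Since $a<0$, on this interval
\[
-h'(x)\ge\int_x^{b(t_1)}e^{a(x-y)}\la(y)\,dy\ge\int_x^{b(t_1)}\la(y)\,dy.
\]
Integrating once more and dividing by $k$, we get
\[
\int_0^{b(t_1)-d}y(1-e^{-y})\,dy\le\frac{h(d)}k\le(1+e^d)\,t_1\longrightarrow0.
\]

\medskip\noindent\emph{Step 2.} We claim that $b(t_2)>2d$ for small $k$. Write $g=(1-e^{-x})+(e^{-x}-1)_+$, and note that $\Gamma_t*(1-e^{-x})=e^{-kt}-e^{-\ell t-x}$. Since $p\ge\Gamma_t*g$ by (P2),
\[
p(2d,t_2)-g(2d)\ge-kt_2+\int_{-2d}^{-d}\Gamma(2d-y,t_2)(e^{-y}-1)\,dy.
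\]
For small $k$, the kernel in this integral is at least $e^{-25d^2/(4t_2)}=k^{5/8}$. So the right-hand side is at least $d^2k^{5/8}-kt_2>0$.

\medskip
If $e^{-b}$ were convex, Step 2 would give $e^{-b(t_1)}\le\frac{79}{80}e^{-d}+\frac1{80}e^{-2d}$. For small $k$ this contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stefan}(ii)]
\emph{Step 1 (Slabs).} For $A>1$ and $d>0$, consider \eqref{eq:obstacle} with $E=A\chi_{\{|x_2|<d\}}$. The solution depends only on $(x_2,t)$, and it lies below the stationary solution
\[
w_\infty(x_2):=\tfrac12(Ad-|x_2|)_+^2-\tfrac A2(d-|x_2|)_+^2.
\]
As $t\to\infty$, it increases to a stationary solution with compact support in $x_2$. By uniqueness, this limit is $w_\infty$. Hence the water region increases to $\{|x_2|<Ad\}$.

\medskip\noindent\emph{Step 2 (Thin wedges).} After a rigid motion, we may assume that $0$ and $Re_1$ belong to $U$ and that $f(0)<f(Re_1)$, for some $R>0$. The function $\varphi(d):=d\,(1+f(de_1))$ is not concave on $(0,R)$, since otherwise $\varphi(d)/d$ would be nonincreasing. We can therefore choose $0<d_1<d_2<d_3<R$ and $y_1,y_2,y_3>0$ such that the points $(d_i,y_i)$ are collinear and
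\[
y_1<\varphi(d_1),\qquad y_2>\varphi(d_2),\qquad y_3<\varphi(d_3).
\]
Let $w^i$ be the slab solution with $d=d_i$ and $A=1+f(d_ie_1)$. By Step 1, there is $T>0$ such that $w^i(y_ie_2,T)>0$ for $i=1,3$, whereas $w^2(\cdot,T)=0$ near $y_2e_2$.

Fix a small $\delta>0$. For small $\e>0$, let
\[
K_\e:=\{0<x_1<R,\ |x_2|<\e x_1,\ |x_l|<\delta\text{ for }3\le l\le n\}\Subset U,
\]
and let $w_\e$ solve \eqref{eq:obstacle} with $E=(1+f)\chi_{K_\e}$. By \eqref{eq:stab},
\[
\e^{-2}w_\e(d_ie_1+\e x,\e^2t)\longrightarrow w^i(x,t)\quad\text{locally uniformly as }\e\to0.
\]
Consider the collinear points $\xi_i:=d_ie_1+\e y_ie_2$. For small $\e$, the convergence gives $\xi_1,\xi_3\in\Omega_{\e^2T}$. Since $y_2>d_2$, a fixed ball around $y_2e_2$ is disjoint from $\e^{-1}(K_\e-d_2e_1)$. The convergence and \eqref{eq:nondeg} then give $\xi_2\notin\Omega_{\e^2T}$. Thus $\Omega_{\e^2T}$ is not convex.

\medskip\noindent\emph{Step 3 (Smooth data).} Apply Step 2 to $f=(1+x_1)^{1/\alpha}$ on $U=\{x_1>-1\}$. Write the resulting polytope as $K=\{l_1>0,\dots,l_N>0\}$ with $l_i$ affine, and set
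\[
\psi_j:=-\frac1j\log\Big(e^{-j(1+x_1)}+\sum_{i=1}^Ne^{-j^2l_i}\Big).
\]
This function is smooth and concave. It is smaller than $\min\{1+x_1,jl_1,\dots,jl_N\}$, and it converges to $1+x_1$ pointwise in $K$. For large $j$, the set $K_j:=\{\psi_j>0\}\subset K$ is smooth and convex. The data $(1+\psi_j^{1/\alpha})\chi_{K_j}$ lie below $(1+f)\chi_K$ and converge to it pointwise. By \eqref{eq:stab}, for large $j$ the corresponding water region at time $\e^2T$ still contains $\xi_1$ and $\xi_3$, and it omits $\xi_2$.
\end{proof}

\end{document}
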